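# The Donaldson–Scaduto conjecture: counterexamples, corrected vertices, and realization of gradient graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Donaldson and Scaduto conjectured that three irreducible $(-2)$-classes with sum zero on a K3 surface $S$ determine a unique special Lagrangian pair of pants in $S\times\mathbb C$. We show that both existence and uniqueness fail on an open set of polarized K3 surfaces of every degree. Near an $A_n$ degeneration, a pair of pants exists exactly when a certain period triangle is empty. In the other cases we construct a smooth replacement with positive first Betti number. We then prove that a gradient graph with spherical edges in a collapsing K3-fibred Calabi–Yau threefold is realized by closed special Lagrangians whenever its vertices have local models, and we give a compact trivalent example. The same method gives a compact simply connected Calabi–Yau threefold which, for one fixed Ricci-flat metric, contains rigid embedded special Lagrangians in infinitely many homology classes.

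## 1. Introduction

### 1.1 The conjectures

"Special Lagrangian" means calibrated by $\operatorname{Re}\Omega$ unless a phase is specified. Let $(S,\omega_1,\omega_2,\omega_3)$ be a hyperkähler 4-manifold and put $\sigma=\omega_1+i\omega_2$. Give $S\times\mathbb C$ the Calabi–Yau structure
$$\omega=\omega_3+\tfrac i2\,dw\wedge d\bar w,\qquad \Omega=dw\wedge\sigma .$$
For $\alpha\in H_2(S,\mathbb Z)$ put $v(\alpha)=(\int_\alpha\omega_j)_j\in\mathbb R^3$ and $Z(\alpha)=\int_\alpha\sigma$.

A *root* is a class with $\alpha^2=-2$. It is *irreducible* if it is represented by an embedded sphere $\Sigma_\alpha$ that is holomorphic for the complex structure in the direction $v(\alpha)$. This sphere is unique. If $\int_\alpha\omega_3=0$, the half-cylinder
$$C_\alpha=\Sigma_\alpha\times\{w: wZ(\alpha)>0\}$$
is special Lagrangian.

Take such classes $\alpha_1,\dots,\alpha_m$ with distinct rays. A **vertex** for them is a connected, properly embedded special Lagrangian $\Pi\subset S\times\mathbb C$ with $m$ ends asymptotic to the $C_{\alpha_i}$. This means that the ends are graphs of normal fields tending to zero in $C^1$, and hence with all derivatives.

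Let $S$ be a K3 surface and let $\alpha_1+\alpha_2+\alpha_3=0$ be irreducible roots. After rotating the triple, $\omega_3$ vanishes on them. The Donaldson–Scaduto conjecture [DS, Conjecture 1] appears in the literature in two forms.

* **(V1)** There is exactly one vertex for $\alpha_1,\alpha_2,\alpha_3$ [BEL, Conjecture 1].
* **(V2)** There is a vertex homeomorphic to a three-holed 3-sphere [EL, Conjecture 1].

These are usually stated for associatives in $S\times\mathbb R^3$. That is equivalent, because the third coordinate is harmonic and tends to zero.

Vertices are the building blocks for a second conjecture ([DS]; see [CL, §6.5]).

* **(R)** Every gradient graph in the base of a Lefschetz K3-fibred Calabi–Yau threefold is a limit of special Lagrangians as the fibres collapse.

**Previous results.** Esfahani and Li [EL] proved (V2) with the K3 surface replaced by an $A_2$ ALE or ALF space. More generally, they treated Gibbons–Hawking spaces whose poles are the vertices of a convex polygon. Bera, Esfahani and Li [BEL] proved uniqueness among holed spheres in those spaces. They record the K3 case as open, even near an $A_2$ degeneration.

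Chiu and Lin [CL] proved (R) for a single edge and for certain loops, and proposed trivalent graphs as the next step. Chiu, Li and Lin [CLL] treat an analogous problem for torus fibrations. Li [L3] proved a partial converse, producing gradient cycles from sequences of calibrated submanifolds.

### 1.2 Results

Let $A_n=\{e_i-e_j\}$ be a root system in the K3 lattice. An **$A_n$ degeneration** with distinct poles $p_1,\dots,p_{n+1}\in\mathbb C$ is a sequence of marked unit-volume hyperkähler K3 surfaces $S_k$ such that:

1. the period maps $v_k$ converge, and the roots in the kernel of the limit are exactly those of $A_n$;
2. $[\omega_3]$ vanishes on $A_n$ for each $k$;
3. $\varepsilon_k^{-1}Z_k(e_i-e_j)\to2\pi(p_i-p_j)$ for some positive $\varepsilon_k\to0$.

Condition 2 is automatic for K3 surfaces with a fixed polarization proportional to $[\omega_3]$.

**Theorem A.** *Consider an $A_n$ degeneration in which $p_1,p_2,p_3$ span a nondegenerate triangle $\Delta$ with no other pole on its boundary. Let $g$ be the number of poles inside $\Delta$. For all large $k$, the roots $e_2-e_3,\ e_3-e_1,\ e_1-e_2$ are irreducible on $S_k$, and the following hold.*

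1. *They have a vertex diffeomorphic to $\#_g(S^1\times S^2)$ minus three points. For $g=0$ this is a three-holed sphere.*
2. *If $g\ge1$, they have no vertex with $b_1=0$.*
3. *If $g\ge1$, they have infinitely many vertices, no two of which are translates.*

*In particular, (V1) and (V2) both fail on a nonempty open subset of the moduli space of polarized K3 surfaces of each degree.*

Next let $(X,\Omega)$ be a compact Calabi–Yau threefold with a Lefschetz K3 fibration $\pi:X\to\mathbb P^1$ having at most one node in each fibre. Let $\omega_t$ be the Ricci-flat metric in the class $[\omega_X]+t^{-1}\pi^*[\omega_{\mathbb P^1}]$. Write $\Omega=dy\wedge\Omega_y$ and $Z_\alpha(y)=\int_\alpha\Omega_y$. A smooth fibre $X_y$ is hyperkähler, with $\omega_3$ its Ricci-flat metric $\omega_y\in[\omega_X]|_{X_y}$ and $\sigma$ a positive multiple of $\Omega_y$.

A **gradient graph** is a finite connected embedded graph $\Gamma\subset\mathbb P^1$ with the following data and properties.

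* It meets the critical values exactly in its leaves.
* Each oriented edge carries a parallel root $\alpha$ with $[\omega_X]\cdot\alpha=0$, irreducible at every regular value on the closed edge. Reversing the edge changes the sign of $\alpha$.
* The form $Z_\alpha\,dy$ is real and positive along the edge.
* At a leaf, $\pm\alpha$ is the vanishing cycle. At every other vertex the outgoing classes sum to zero.

**Theorem B.** *Suppose that at each non-leaf vertex $y$ of $\Gamma$ the outgoing classes have a vertex $\Pi_y\subset X_y\times\mathbb C$. Then for all small $t$ there is a closed embedded special Lagrangian $L_t\subset(X,\omega_t)$ with $\pi(L_t)\to\Gamma$ in Hausdorff distance. It is a connected sum of the end compactifications of the $\Pi_y$ and $b_1(\Gamma)$ copies of $S^1\times S^2$.*

No transversality of $\Gamma$ or rigidity of the $\Pi_y$ is assumed. Theorem A(1) supplies the hypothesis at trivalent vertices near an $A_n$ degeneration. The case of one edge is the existence theorem of [CL].

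**Theorem C.** *There are smooth hypersurfaces of bidegree $(2,4)$ in $\mathbb P^1\times\mathbb P^3$ containing, for all small $t$, an embedded special Lagrangian 3-sphere that collapses to a tree with one trivalent vertex and three leaves.*

Our estimates do not depend on the diameter of the submanifold. This gives one more result.

**Theorem D.** *There is a compact simply connected Calabi–Yau threefold, with a fixed Ricci-flat metric, containing embedded special Lagrangians diffeomorphic to $\mathbb{RP}^3\#\mathbb{RP}^3$ whose phases are dense in the circle. They are rigid. For large $R$, those of volume at most $R$ represent at least $cR^2$ homology classes, with $c>0$.*

The constructions in [Br, HS, CL] give finitely many classes for any one metric. I know of no earlier example with holonomy $SU(3)$ and infinitely many.

**What is not proved.** The counterexamples lie on real hypersurfaces in the full hyperkähler moduli space, so a generic form of (V1) and (V2) may survive there. They are open in the polarized setting, which is the one relevant to Calabi–Yau threefolds. We do not prove uniqueness when $g=0$, or the existence of vertices on arbitrary K3 surfaces. Edges with reducible or higher-genus fibres are not treated.

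## 2. A uniform perturbation theorem

On a long tube $S^2\times\mathbb R$, the harmonic form $ds$ prevents a uniform estimate for $d+d^*$. Its coefficient is, however, a period of $*\eta$. The special Lagrangian equation lets us prescribe these periods exactly.

We use Poincaré duality in this form: a 2-form $\beta$ on an oriented 3-manifold is exact if and only if $\int\tau\wedge\beta=0$ for all compactly supported closed 1-forms $\tau$.

### 2.1 A Liouville lemma

Let $N$ be a complete connected oriented Riemannian 3-manifold and $r$ a positive continuous function on it. Call $(N,r)$ **tame** if the complement of a compact set consists of finitely many ends $S^2\times(1,\infty)$, possibly none. On each end we require that $r^{-2}g_N$ is uniformly equivalent to $g_{S^2}+ds^2$, and that $r$ is comparable to a power of $s$.

**Lemma 2.1.** *Let $(N,r)$ be tame. If $\eta$ is a closed 1-form with $|\eta|\le Cr$ and $*\eta$ exact, then $\eta=0$.*

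*Proof.* Let $N_j$ be obtained by cutting the ends at $s=j$, and put $E_j=\int_{N_j}|\eta|^2$. On each slab $S^2\times[j,j+1]$ write $\eta=du$, with $u$ of mean zero. Let $\chi(s)$ cut off from 1 to 0 across the slab. The form equal to $\eta$ on $N_j$, to $d(\chi u)$ on the slabs, and to zero elsewhere is closed and compactly supported. It therefore pairs to zero with $*\eta$.

The Poincaré inequality on the slabs now gives $E_j\le C(E_{j+1}-E_j)$, with $C$ independent of $j$. So $E_j$ grows exponentially unless it is identically zero. The bound on $\eta$ allows only polynomial growth. ∎

### 2.2 The theorem

Let $f:L\to(M,\omega,\Omega)$ be an immersion of an oriented 3-manifold in a Calabi–Yau threefold, which need not be complete. For a small 1-form $\eta$ put $F(s,x)=\exp_{f(x)}(-sJf_*\eta^\sharp)$ and $f_\eta=F(1,\cdot)$. Define
$$A(\eta)=\int_0^1\iota_{\partial_s}F^*\omega\,ds,\qquad B(\eta)=\int_0^1\iota_{\partial_s}F^*\operatorname{Im}\Omega\,ds .$$
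Then
$$f_\eta^*\omega=f^*\omega+dA(\eta),\qquad f_\eta^*\operatorname{Im}\Omega=f^*\operatorname{Im}\Omega+dB(\eta).$$
If $f$ is special Lagrangian, the linearizations of $A$ and $B$ at zero are $\eta$ and $-*\eta$ [Mc].

Given a scale function $r>0$ on $L$, let $|\cdot|_{0,\alpha}$ be the supremum of the $C^{0,\alpha}$ norms on the balls $B(x,r(x))$, with distances measured in units of $r(x)$. Put
$$\|\eta\|=\sup r^{-1}|\eta|+|\nabla\eta|_{0,\alpha}.$$

**Theorem 2.2.** *Let $f_k:L_k\to(M_k,\omega_k,\Omega_k)$ be immersions with complete induced metrics. Let $r_k$ be scale functions, each bounded above and away from zero. Assume the following.*

* **(H1)** *For every subsequence and all $x_k\in L_k$, rescale lengths by $r_k(x_k)^{-1}$. Then a further subsequence of the pointed immersions and ambient structures converges smoothly on compact sets to a special Lagrangian immersion of some $N$. Also $r_k/r_k(x_k)\to r$ locally uniformly, and $(N,r)$ is tame.*
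* **(H2)** *$f_k^*\omega_k=da_k$ and $f_k^*\operatorname{Im}\Omega_k=db_k$ weakly, where $a_k,b_k\in L^2$ and $\sup r_k^{-1}|b_k|\to0$.*

*Then for large $k$ there are smooth $\eta_k$ with $\|\eta_k\|\to0$ such that $(f_k)_{\eta_k}$ is special Lagrangian and $b_k+B(\eta_k)$ is exact. If $L_k$ is noncompact, $\eta_k$ tends to zero in $C^1$ at infinity.*

No rate of convergence is required.

*Proof.* For a 1-form $a$ and a 2-form $b$ put
$$[a,b]=|da|_{0,\alpha}+|db|_{0,\alpha}+\sup r_k^{-1}|b| .$$

*Step 1: local estimates.* By (H1) and compactness, for large $k$ the geometry at scale $r_k$ is uniformly bounded. So there is a uniform Schauder estimate
$$\|\eta\|\le C\big(|d\eta|_{0,\alpha}+|d{*\eta}|_{0,\alpha}+\sup r_k^{-1}|\eta|\big).\tag{2.1}$$

The values of $dA(\eta)$, $dB(\eta)$ and $B(\eta)$ at $x$ are smooth functions of $(x,\eta(x),\nabla\eta(x))$. After rescaling, these functions converge smoothly along subsequences to those of a special Lagrangian. Hence for each $\epsilon>0$ there is $\delta>0$ such that, for large $k$ and $\|\eta\|,\|\eta'\|\le\delta$,
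$$\big[A(\eta)-A(\eta')-(\eta-\eta'),\ B(\eta)-B(\eta')+*(\eta-\eta')\big]\le\epsilon\|\eta-\eta'\|.\tag{2.2}$$
Also $|A(\eta)|+|B(\eta)|\le C|\eta|$ pointwise.

*Step 2: the linear problem.* Let $\mathcal Z$ be the $L^2$ closure of the compactly supported closed 1-forms. For $a,b\in L^2$ with $[a,b]<\infty$ define
$$P(a,b)=a+\operatorname{pr}_{\mathcal Z}(*b-a).$$
Then $\eta=P(a,b)$ satisfies $d\eta=da$, and $*\eta-b$ is exact. In particular $d{*\eta}=db$, so interior estimates give $\|\eta\|<\infty$. Note that $P(\eta,*\eta)=\eta$. We claim that
$$\|P(a,b)\|\le C_0[a,b]\tag{2.3}$$
for large $k$, with $C_0$ independent of $k$.

Otherwise, along a subsequence, there are $\eta_k=P(a_k',b_k')$ with $\|\eta_k\|=1$ and $[a_k',b_k']\to0$. By (2.1) there are points with $|\eta_k(x_k)|\ge c\,r_k(x_k)$. Rescale there and pass to a limit. We obtain a nonzero closed form $\eta$ on a tame $(N,r)$ with $|\eta|\le r$.

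A compactly supported closed 1-form $\tau$ on $N$ can be transplanted to $L_k$. In the rescaled metrics,
$$\int\tau\wedge*\eta_k=\int\tau\wedge b_k'\to0 .$$
Thus $*\eta$ is exact, contradicting Lemma 2.1.

*Step 3: iteration.* Put $\Phi(\eta)=(a_k+A(\eta),-b_k-B(\eta))$ and $T(\eta)=\eta-P\Phi(\eta)$. The map $T$ preserves $L^2$. Take $\epsilon=1/(2C_0)$. By (2.2) and (2.3), $T$ is $\frac12$-Lipschitz for $\|\cdot\|$ on the $L^2$ forms with $\|\eta\|\le\delta$.

By (H1) and (H2), $[\Phi(0)]\to0$. So for large $k$ the iterates $\eta^j=T^j(0)$ converge in norm to some $\eta$ with $\|\eta\|\le2C_0[\Phi(0)]$.

The forms $\zeta^j=P\Phi(\eta^j)=\eta^j-\eta^{j+1}$ tend to zero. We have $d\zeta^j=f_{\eta^j}^*\omega_k$, and $*\zeta^j+b_k+B(\eta^j)$ is exact. In the limit, $f_\eta^*\omega_k=0$ and $b_k+B(\eta)$ is exact. The latter gives $f_\eta^*\operatorname{Im}\Omega_k=0$. Elliptic regularity gives smoothness.

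Each $\eta^j$ lies in $L^2$ and is bounded in $C^{1,\alpha}$, so it tends to zero in $C^1$ at infinity. The same holds for the uniform limit $\eta$. ∎

**Remark 2.3 (embeddedness).** Suppose the $f_k$ are embeddings, and in (H1) the whole of $f_k(L_k)$ converges with multiplicity one to a properly embedded $N$. Then the perturbed maps are injective for large $k$.

Indeed, suppose $x_k\neq x_k'$ have the same image, with $r_k(x_k)\ge r_k(x_k')$, and rescale at $x_k$. Both points converge to the same point of $N$. Near that point the perturbed maps converge in $C^1$ to an embedding, a contradiction.

### 2.3 Inserting a vertex

We verify (H2) using Bogovskiĭ's solution of the divergence equation in $W_0^{1,4}\subset C^0$ [Bo].

**(Bog)** Let $K$ be a compact connected oriented 3-manifold with boundary, and $\psi$ a bounded 3-form with $\int_K\psi=0$. Then $\psi=db$ for a continuous $b$ vanishing on $\partial K$, with $\sup|b|\le C_K\sup|\psi|$.

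**Lemma 2.4.** *Let $\Pi\subset S\times\mathbb C$ be a vertex, and let $U\subset S$ be an open set containing the closure of its projection. Let $(\omega_k,\Omega_k)$ be Calabi–Yau structures on $U\times\{|w|<R_k\}$, with $R_k\to\infty$, converging smoothly on compact sets to the product structure. Assume $\operatorname{Im}\Omega_k=d\Theta_k$.*

*Let $T_{i,k}$ be submanifolds swept out by spheres in the slices $w=\mathrm{const}$, converging smoothly on compact subsets of $\{w\ne0\}$ to $C_{\alpha_i}$. Assume that $\operatorname{Im}\Omega_k$ vanishes on $T_{i,k}$ and that $\Theta_k$ integrates to zero on these spheres.*

*Then there are $\rho_k\to\infty$ and embedded submanifolds $\Pi_k$ with these properties.*

1. *$\Pi_k$ equals $\bigcup_iT_{i,k}$ where $|w|\ge\rho_k$, and is a small deformation of $\Pi$ where $|w|\le\rho_k$.*
2. *For base points with $|w|\le2\rho_k$, the pointed submanifolds subconverge smoothly to $\Pi$ or to a full cylinder.*
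3. *$\operatorname{Im}\Omega_k|_{\Pi_k}=db_k$, with $b_k$ supported in $|w|\le\rho_k$ and $\sup|b_k|\to0$.*

*Proof.* Put $\Theta=\operatorname{Im}(w\sigma)$, a primitive of $\operatorname{Im}\Omega$. By Stokes' theorem its integral over a cross-section of an end of $\Pi$ does not depend on the section. For a section near a point $w_0$ of the ray, the integral is
$$\operatorname{Im}(w_0Z(\alpha_i))+\int\operatorname{Im}((w-w_0)\sigma).$$
The first term is zero, and the second tends to zero at infinity. So the integral vanishes, as it does on $C_{\alpha_i}$.

Fix a large $R$. Cut off the normal fields defining the ends between distances $R$ and $R+1$, obtaining $\Pi^R$. On each cut-off slab, $\operatorname{Im}\Omega$ has integral zero, and it tends to zero uniformly as $R\to\infty$. By (Bog), $\operatorname{Im}\Omega|_{\Pi^R}=db^R$, with $b^R$ supported in the slabs and $\sup|b^R|\to0$.

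Keeping $R$ fixed, interpolate between $\Pi^R$ and the $T_{i,k}$ over $R+2\le|w|\le R+3$. On the compact part $|w|\le R+4$, the pullback of $\operatorname{Im}\Omega_k$ converges uniformly to $db^R$ as $k\to\infty$. Its integral is zero by Stokes' theorem. By (Bog), the difference has a primitive that tends to zero and vanishes on the boundary.

Finally let $R=R(k)\to\infty$ so slowly that all these convergences hold on $|w|\le 4R$, and take $\rho_k=R(k)+4$. ∎

## 3. Vertices in Gibbons–Hawking spaces

Let $M$ be the Gibbons–Hawking ALE space with distinct poles $p_j\in\mathbb R^2\times\{0\}$. Thus $x:M\to\mathbb R^3$ is the quotient by a circle action, which is free except for one fixed point over each pole, and
$$V=\sum_j\frac1{2|x-p_j|},\qquad d\theta=-*dV,\qquad \omega_1=\theta\wedge dx_1+V\,dx_2\wedge dx_3,$$
with $\omega_2,\omega_3$ defined cyclically. The preimage of a segment joining two poles, and containing no other pole, is a holomorphic sphere. It is Lagrangian for $\omega_3$.

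**Proposition 3.1.** *Let $\Delta$ be a nondegenerate triangle whose vertices are poles, with no other pole on $\partial\Delta$ and $g$ poles inside. The spheres over its edges, with either cyclic orientation, have a vertex diffeomorphic to $\#_g(S^1\times S^2)$ minus three points.*

The reduction to a real Monge–Ampère equation and the use of tangent cones follow [EL]. The new ingredient is a point mass at each interior pole. It opens a hole, as in the amoeba of a Harnack curve [KO].

*Proof.* **Step 1: the equation.** Let $I$ be the set of interior poles, and choose numbers $a_p>0$. Let $\varphi\in C(\Delta)$ be the convex Alexandrov solution of
$$\det D^2\varphi=V+\sum_{p\in I}a_p\delta_p,\qquad \varphi|_{\partial\Delta}=0 .$$
It exists because the right side is a finite measure. In dimension two, a positive lower bound on the right side implies strict convexity in the interior. Caffarelli's theory then makes $\varphi$ smooth on $\operatorname{int}\Delta\setminus I$. See [Fi] for these facts. Extend $\varphi$ by $+\infty$.

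Let $G^\circ$ be the graph of $\xi=\nabla\varphi(x)$ over $\operatorname{int}\Delta\setminus I$. Put $w=\xi_2+i\xi_1$, and let $\Pi^\circ$ be the preimage of $G^\circ$ in $\{x_3=0\}\subset M\times\mathbb C$. On $\Pi^\circ$,
$$\omega=(V-\det D^2\varphi)\,dx_1\wedge dx_2=0,\qquad \Omega=(\varphi_{11}+\varphi_{22})\,\theta\wedge dx_1\wedge dx_2 .$$
So $\Pi^\circ$ is special Lagrangian. Let $\Pi$ be its closure.

**Step 2: the closure.** First, $\varphi$ has no subgradient at a point of an open edge. Suppose it had one at the origin, with $\Delta\subset\{x_2\ge0\}$. Subtracting a multiple of $x_2$ gives a convex $u\ge0$ that vanishes on the edge and has $u(0,h)=o(h)$. The triangle spanned by the edge and $(0,h)$ has area comparable to $h$, and $u$ has oscillation $o(h)$ on it. But by affine normalization, $\det D^2u\ge c$ on a triangle forces the oscillation to be at least $c'$ times the area. This is a contradiction.

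The graph of the subdifferential is therefore
$$G=G^\circ\cup\bigcup_p\{p\}\times K_p,\qquad K_p=\partial\varphi(p),$$
where $p$ runs over $I$ and the three corners. Each nonempty $K_p$ is closed and convex with nonempty interior. For $p\in I$ it is compact of area $a_p$. At a corner, its recession cone is the normal cone of $\Delta$.

By Minty's theorem [RW, Chapter 12], the graph of such a subdifferential is an entire 1-Lipschitz graph over the diagonal $x=\xi$. In particular $G$ is a topological surface. By invariance of domain, the closure of $G^\circ$ adds exactly the curves $\{p\}\times\partial K_p$.

The formula for $\Omega$ bounds the volume of $\Pi^\circ$ by a constant times the Euclidean area of $G^\circ$. Hence $\operatorname{Vol}(\Pi^\circ\cap\{|w-w_0|\le R\})\le C(R)$, uniformly in $w_0$. The boundary of the current $[\Pi^\circ]$ is a locally flat 2-chain supported on a set of $\mathcal H^2$-measure zero, so it vanishes [Fe, 4.1.20]. Thus $\Pi$ supports a calibrated integral cycle.

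We will take limits of this cycle under dilations and translations. The corresponding images of $G$ are again subdifferential graphs, so they subconverge as Lipschitz graphs. Consequently:

$(*)$ *Away from the fixed locus, each limit cycle is the preimage of the limit graph, with multiplicity one. The fixed locus is 2-dimensional and carries no mass.*

**Step 3: smoothness.** Fix $\xi_0\in\partial K_p$ and take a tangent cone of $\Pi$ at the corresponding point. The dilations act on $G$ by
$$(x,\xi)\mapsto(\rho^{-2}(x-p),\ \rho^{-1}(\xi-\xi_0)),\qquad\rho\to0.$$
The limit graph is maximal and cyclically monotone. So it has the form $G_\infty=\{x\in\partial\psi(\xi)\}$, where $\psi:\mathbb R^2\to[0,\infty]$ is convex and lower semicontinuous with $\psi(0)=0$. It has three properties.

* $\psi$ vanishes on the open cone generated by $\operatorname{int}K_p-\xi_0$.
* By $(*)$, the set $G_\infty\cap\{x\ne0\}$ is nonempty and invariant under $(x,\xi)\mapsto(s^2x,s\xi)$ for $s>0$.
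* Put $D=\operatorname{int}\{\psi<\infty\}$. On $D^+=D\cap\{\psi>0\}$, the function $\psi$ is a smooth solution of $\det D^2\psi=2|\nabla\psi|$.

For the last property, note that the rescaled Legendre transforms $\psi_\rho$ of $\varphi$ converge to $\psi$ locally uniformly on $D$. On compact subsets of $D^+$ their gradients are bounded above and away from zero, and
$$\det D^2\psi_\rho=\frac{1}{\rho^2V(p+\rho^2\nabla\psi_\rho)}=(2+o(1))|\nabla\psi_\rho| .$$
The two-dimensional regularity theory used in Step 1 applies to the limit.

We claim that $D^+$ is empty. If not, dilation invariance gives $\psi=|\xi|^3h(\vartheta)$ on $D^+$, where $\vartheta=\arg\xi$. Join a point of $D^+$ to the open cone where $\psi=0$ by a segment whose line avoids the origin. This segment lies in $D$, where $\psi$ is locally Lipschitz. We obtain an angular interval on which $h>0$, $h'$ is bounded, and $h\to0$ at one end. The equation reads
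$$6hh''=4h'^2-18h^2+2\sqrt{9h^2+h'^2}.$$
Where $h\le1/6$, the right side is at least $|h'|$, so $h''\ge\frac16|(\log h)'|$. Integrating up to the endpoint contradicts the boundedness of $h'$.

Thus $\psi$ is zero on $\overline D$ and $+\infty$ elsewhere. The set $\partial D$ is the projection of $G_\infty\cap\{x\neq0\}$, so it is nonempty and dilation invariant. Hence $\overline D$ is a half-plane or a sector of angle less than $\pi$.

In the second case $G_\infty$ contains an open subset of $\{\xi=0\}$, whose preimage is not Lagrangian. So $\overline D$ is a half-plane, and $G_\infty\cap\{x\ne0\}$ is a ray times a line. The tangent cone is then a 3-plane of multiplicity one. By Allard's theorem, $\Pi$ is smooth and embedded near the point.

**Step 4: the ends.** Suppose $(x_j,\xi_j)\in G^\circ$, with $|\xi_j|\to\infty$ and $x_j$ converging to a point that is not a pole. That point lies on an open edge $e$. For all $z\in\Delta$,
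$$\langle\xi_j,z-x_j\rangle\le-\varphi(x_j)\to0 .$$
Take $z-x_j$ to be a fixed small vector parallel to $e$, of either sign. This shows that the tangential part of $\xi_j$ tends to zero. Taking $z$ in the interior shows that the normal part points outward. So the distance from $\xi_j$ to the outward normal ray of $e$ through the origin tends to zero.

Now take any divergent sequence in $\Pi$, and translate its $w$-coordinates to zero. A subsequence of the translated cycles converges. By the monotonicity formula, the support of the limit contains the limit point.

By the previous paragraph and $(*)$, the limit is supported on the sphere over one edge times a line. That line is the limit of the translated normal rays. By the constancy theorem and $(*)$, the limit is this full cylinder with multiplicity one. Allard's theorem makes the convergence smooth. Since the cylinder contains the limit point, the original sequence approaches the normal ray.

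So sufficiently far out, $\Pi$ is a small graph over a piece of one of the three half-cylinders near each of its points. Each half-cylinder occurs arbitrarily far out, because $\nabla\varphi$ blows up at each open edge. By continuation, $\Pi$ has exactly three ends, with the required asymptotics. The map $w\mapsto-w$ gives the vertex for the opposite orientation.

**Step 5: topology.** The quotient $\Pi/S^1=\overline{G^\circ}$ is a closed disc with $g$ open discs and three outer boundary points removed. The action is free over its interior and trivial over its boundary. Hence $\Pi$ is $\#_g(S^1\times S^2)$ minus three points. ∎

## 4. Proof of Theorem A

It is enough to prove the assertions along a subsequence of any given subsequence.

### 4.1 The bubble

The quadratic forms $|v_k(\delta)|^2-\delta^2$ on the K3 lattice are uniformly positive definite. The kernel of $\lim v_k$ is negative definite. So condition 1 alone gives:

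**(F)** If $\delta_k\neq0$, $\delta_k^2\ge-2$ and $v_k(\delta_k)\to0$, then $\delta_k\in A_n$ for large $k$.

The next lemma is of a known type; compare [Ta].

**Lemma 4.1.** *Multiply the hyperkähler forms of $S_k$ by $\varepsilon_k^{-1}$. There are points $o_k$ such that $(S_k,o_k)$ subconverges smoothly to the Gibbons–Hawking space $M$ with poles $\{p_j\}$ or $\{-p_j\}$, with $H_2(M)$ identified with the lattice spanned by $A_n$. At base points whose distance from $o_k$ tends to infinity, the limit is flat $\mathbb R^4$.*

*Proof.* Because the periods converge, the unit-volume metrics converge to a compact K3 orbifold ([An]; [OO, Chapter 6]). They are therefore uniformly noncollapsed. Their $L^2$ curvature is fixed by Gauss–Bonnet.

Consider a pointed limit with bounded curvature, taken after multiplying the metrics by $\lambda_k^{-1}\to\infty$. It is flat $\mathbb R^4$ or a nonflat ALE space [BKN]. In the second case its second homology is an ADE root lattice, and each root has nonzero period [Kr]. Transplant such a root to $S_k$. By (F) it lies in $A_n$, and condition 3 shows that $\lambda_k$ is comparable to $\varepsilon_k$.

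By Riemann–Roch, each root of $A_n$ is represented by a possibly reducible holomorphic curve of area $O(\varepsilon_k)$. The monotonicity formula therefore forces $\max|\mathrm{Rm}|\to\infty$. Rescaling at a point of maximal curvature shows that $\max|\mathrm{Rm}|$ is comparable to $\varepsilon_k^{-1}$. So the rescaled metrics in the lemma have bounded geometry.

By (F), the irreducible components of these curves have classes in $A_n$. Each curve is connected, since each of its connected components has square at most $-2$. By monotonicity, their rescaled diameters are bounded. Since $A_n$ is an irreducible root system, they all lie within bounded distance of one point $o_k$.

Every nonflat limit contains a compact cycle whose class $\delta$ is in $A_n$. As $\delta^2\ne0$, this cycle meets the curve of class $\delta$. So nonflat limits occur only at bounded distance from $o_k$. The limit at $o_k$ contains all the curves, so its root system is exactly $A_n$. By [Kr] it is a Gibbons–Hawking space. Its periods determine its poles up to translation and overall sign. ∎

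The spheres in $M$ over the edges of the triangle are rigid, and $[\omega_3]$ vanishes on their classes in $S_k$. By the implicit function theorem [Mc], they deform to special Lagrangian spheres of nearby phases in $S_k$. This proves irreducibility. Call these spheres $\Sigma_{i,k}$.

Let $U\subset M$ be a large smooth bounded domain onto which $M$ retracts. We regard it as a subset of $S_k$. By condition 2, the form $\omega_3$ of $S_k$ is exact on $U$.

### 4.2 Existence

Apply Lemma 2.4 to the vertex of Proposition 3.1. Use the structures induced from $S_k\times\mathbb C$, the primitives $\Theta_k=\operatorname{Im}(w\sigma_k)$, and the half-cylinders over the $\Sigma_{i,k}$.

The symplectic form on $\Pi_k$ is exact and compactly supported. It has a compactly supported primitive because $H^1(S^2)=0$. With $r_k=1$, all pointed limits are $\Pi$ or cylinders, and these are tame. Theorem 2.2 and Remark 2.3 prove assertion 1.

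### 4.3 Nonexistence

Let $g\ge1$. Suppose that $\Pi_k\subset S_k\times\mathbb C$ are vertices with $b_1=0$. We use the rescaled metrics.

**Confinement.** Choose orthonormal linear coordinates $u,u'$ on $\mathbb C$, neither of which is constant on any of the three rays. They are proper harmonic functions on $\Pi_k$. Since $\Pi_k$ is Lagrangian,
$$|\nabla u|^2+|\nabla u'|^2=1.$$
The flux $\int_{\{u=c\}}|\nabla u|$ is independent of the regular value $c$. Letting $c\to\infty$ bounds it by $\sum_i\operatorname{Area}\Sigma_{i,k}\le m$, where $m$ is independent of $k$. The same holds for $u'$. The coarea formula gives
$$\operatorname{Vol}(\Pi_k\cap\{|w-w_0|\le R\})\le4mR$$
for all $w_0$ and $R$.

Suppose $\Pi_k$ had points whose projections to $S_k$ diverge from $o_k$. By Lemma 4.1 the ambient spaces there converge to $\mathbb R^6$. The monotonicity formula would give $\frac{4\pi}3R^3\le4mR$ for every $R$, which is false. So, after enlarging $U$, we may assume that $\Pi_k\subset U'\times\mathbb C$ for a fixed $U'\Subset U$.

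**A test sphere.** Choose an interior pole $p$, and a ray from $p$ in the plane that avoids all other poles. The ray crosses exactly one edge, say the first. Let $M_k'$ be the Gibbons–Hawking space obtained by adding a pole $q_k$ on this ray, with $q_k\to\infty$. Then $M_k'\to M$ on compact sets. The symplectic manifold $(M_k',\omega_3)$ is exact and convex at infinity.

Let $\Sigma_1',\Sigma_2',\Sigma_3'\subset M_k'$ be the spheres over the edges, and let $T$ be the Lagrangian sphere over $[p,q_k]$. Then $T$ is disjoint from $\Sigma_2'$ and $\Sigma_3'$, and meets $\Sigma_1'$ cleanly in one circle. For exact Lagrangians with connected clean intersection, Floer homology with $\mathbb Z/2$ coefficients is the homology of the intersection [Po]. Hence
$$HF(T,\Sigma_1')\cong H_*(S^1;\mathbb Z/2),\qquad HF(T,\Sigma_2')=HF(T,\Sigma_3')=0.\tag{4.1}$$

On $U$, the forms $\omega_3$ of $S_k$ and of $M_k'$ are exact, and their difference tends to zero smoothly. Moser's argument gives symplectic embeddings of $U'\subset S_k$ into $M_k'$ tending to the identity. For large $k$ the image of $\Sigma_{i,k}$ is a Lagrangian sphere $C^1$-close to $\Sigma_i'$, and so is Hamiltonian isotopic to it. The image of $\Pi_k$ is an embedded Lagrangian in $M_k'\times\mathbb C$.

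In a Weinstein neighbourhood, each end of this Lagrangian is the graph of an exact 1-form tending to zero. Cut off a primitive far out to make the ends exactly cylindrical. Then bend the three rays to be horizontal at infinity. This gives an embedded Lagrangian cobordism with three ends. It is exact because $b_1(\Pi_k)=0$.

By Biran–Cornea [BC], the Floer homologies of a closed exact Lagrangian with the three ends of such a cobordism fit into an exact triangle. If two of them vanish, so does the third. This contradicts (4.1) and proves assertion 2.

### 4.4 Nonuniqueness

Fix a large $k$ and a vertex $\Pi$ from assertion 1, with $g\ge1$. It carries a compactly supported closed 2-form $\beta$ that is not exact, namely the dual of a circle in an $S^1\times S^2$ summand.

Apply Theorem 2.2 to the constant sequence $L_j=\Pi$, with $r_j=1$, $a_j=0$ and $b_j=\beta/j$. We obtain forms $\eta_j\to0$. They are nonzero, because $b_j+B(\eta_j)$ is exact. Their graphs give infinitely many distinct vertices with the same asymptotic half-cylinders. No nonzero translation preserves the three asymptotic lines. This proves assertion 3.

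### 4.5 Open sets of counterexamples

Let $h$ be a primitive polarization class. Its orthogonal complement contains $E_8(-1)$, and hence a primitive $A_3$ lattice. Choose a very general period $\sigma_\infty$ orthogonal to $h$ and $A_3$. The roots orthogonal to both $\sigma_\infty$ and $h$ are exactly those of $A_3$.

Take a triangle with a fourth point inside. Choose periods $\sigma_k=\sigma_\infty+\varepsilon_k\tau+O(\varepsilon_k^2)$ in $h^\perp$, with $\tau\in A_3\otimes\mathbb C$ realizing condition 3 for these four points. By (F), for large $k$ no root is orthogonal to both $\sigma_k$ and $h$. Surjectivity of the period map gives an $A_3$ degeneration of polarized K3 surfaces with $g=1$.

Moving $\sigma_k$ by $o(\varepsilon_k)$ within the polarized period domain gives another such degeneration. So assertions 1–3 hold on a whole neighbourhood of $\sigma_k$ for large $k$. This completes the proof of Theorem A. ∎

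## 5. Proof of Theorem B

### 5.1 The metric

Let $\Omega_t$ be the positive multiple of $\Omega$ normalized by $\omega_t$. We use the following consequences of Li's description of the collapsing metrics ([L2, §2 and Theorem 4.1] and [L1]; see also [CL, §§3, 4.1]). Let $t=t_k\to0$.

* **(M1)** Suppose $y_k$ tends to a regular value $y_\infty$. In the base coordinate $t^{-1/2}(y-y_k)$, the metrics $\omega_t$ converge to the product of $\omega_{y_\infty}$ with a flat metric.

Near each node there are coordinates with $y=z_1^2+z_2^2+z_3^2$ in which the following hold.

* **(M2)** In the coordinates $\hat z=t^{-1/3}z$, the metrics $t^{-1/3}\omega_t$ converge to a complete $SO(3)$-invariant Calabi–Yau metric on $\mathbb C^3$. On each plane $e^{i\vartheta}\mathbb R^3$, this metric is uniformly equivalent at infinity to $d\rho^2+\rho^{1/2}g_{S^2}$, where $\rho=|\hat z|^2$.
* **(M3)** Suppose $y_k\to0$ and $t^{-2/3}|y_k|\to\infty$. Use the coordinates $z/\sqrt y\in Q=\{\sum\zeta_j^2=1\}$ and $t^{-1/2}|y_k|^{-1/4}(y-y_k)$. Then $|y_k|^{-1/2}\omega_t$ converges to the product of the Eguchi–Hanson metric on $Q$ with a flat metric. Also, $|y|^{-1/2}\omega_y$ converges to the Eguchi–Hanson metric as $y\to0$.

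Convergence is on compact sets. Only $C^0$ convergence is needed from [L2], since interior estimates for Ricci-flat Kähler metrics make it smooth.

By Vey's volume-preserving Morse lemma [Ve], we can change $z$ and $y$ so that, in addition, $\Omega=dz_1\wedge dz_2\wedge dz_3$. After composing with an element of $SO(3,\mathbb C)$, this change has the form $z\mapsto\lambda z+O(|z|^2)$. It preserves fibres, and changes $z/\sqrt y$ by $O(|y|^{1/2})$ on compact subsets of $Q$. Hence (M2) and (M3) remain valid.

In these coordinates the vanishing cycle satisfies $Z_\alpha dy=\pm d(\frac{4\pi}3y^{3/2})$. After multiplying $z$ by a cube root of unity, the edge ending at the node is the positive real $y$-axis.

The plane $\mathbb R^3$ lies over this axis, and $\operatorname{Im}\Omega$ vanishes on it. It is Lagrangian for the limit metric in (M2), because a closed $SO(3)$-invariant 2-form on $\mathbb R^3$ is zero. With $r=(1+\rho)^{1/4}$ it is tame: take $s=\rho^{3/4}$.

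### 5.2 The approximate solution

Fix any sequence $t_k\to0$.

*Edges.* Take the union of the spheres $\Sigma_\alpha\subset X_y$ over each edge. They depend smoothly on $y$ by rigidity and uniqueness. On each sphere $\Omega_y$ has constant phase $\arg Z_\alpha(y)$. So $\operatorname{Im}\Omega$ vanishes identically on this tube.

*Leaves.* By (M3), rigidity and uniqueness, the spheres $\Sigma_\alpha/\sqrt y$ converge smoothly to $S^2=Q\cap\mathbb R^3$ as $y\to0$. Replace $\Sigma_\alpha$ by $\sqrt y\,S^2$ for $0\le y\le\delta_k$, and interpolate within the fibres for $\delta_k\le y\le2\delta_k$. This caps the tube smoothly by a ball in $\mathbb R^3$. Let $\delta_k\to0$ so slowly that $t_k^{-2/3}\delta_k\to\infty$, and that all derivatives of this family of spheres in the stretched base coordinate of (M3) tend to zero.

*Other vertices.* Over a small disc around such a vertex $y$, the fibration retracts to $X_y$. Hence $\operatorname{Im}\Omega_{t_k}=d\Theta_k$ there. Subtracting a closed form, we may assume that $\Theta_k|_{X_y}$ is exact. By Stokes' theorem, $\Theta_k$ then integrates to zero on every sphere of the adjacent tubes. By (M1), Lemma 2.4 applies and inserts $\Pi_y$.

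We obtain a closed embedded 3-manifold $L_k$ with the topology stated in Theorem B.

### 5.3 The hypotheses of Theorem 2.2

Near a leaf put $r_k=\min\{1,c(|y|+t_k^{2/3})^{1/4}\}$, with $c$ so large that $r_k=1$ near the boundary of the chart. Put $r_k=1$ elsewhere.

By (M1)–(M3) and Lemma 2.4, each pointed rescaled limit is one of the following:

* a cylinder $S^2\times\mathbb R$ in $X_y\times\mathbb C$;
* one of the vertices $\Pi_y$;
* the cylinder $S^2\times\mathbb R$ in $Q\times\mathbb C$;
* the plane $\mathbb R^3$ in the limit of (M2).

All are tame special Lagrangians, so (H1) holds.

Since $H_1(S^2)=0$, Mayer–Vietoris shows that $H_2(L_k)$ is generated by the edge spheres and by cycles in the $\Pi_y$. The class $[\omega_t]$ vanishes on the edge spheres. A cycle in $\Pi_y$ is homologous in $X$ to its projection to $X_y$. The class $[\omega_y]$ vanishes on that projection, because $\Pi_y$ is Lagrangian and $dw\wedge d\bar w$ is exact. Thus $\omega_{t_k}|_{L_k}$ is exact.

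The form $\operatorname{Im}\Omega_{t_k}|_{L_k}$ is supported in the vertex regions and in the leaf regions $\delta_k\le y\le2\delta_k$. Lemma 2.4 gives the required primitive in the vertex regions.

Cut each leaf region along fibres into slabs of length comparable to $r_k$. After rescaling, these slabs are uniformly bi-Lipschitz to $S^2\times[0,1]$. On each slab $\int\operatorname{Im}\Omega=\operatorname{Im}\int Z_\alpha\,dy=0$. By (H1), the integrand $\operatorname{Im}\Omega_{t_k}|_{L_k}$ tends to zero uniformly in norm. So (Bog) gives primitives of size $o(r_k)$ that vanish on the slab boundaries. This proves (H2).

Theorem 2.2 and Remark 2.3 give embedded special Lagrangians whose projections converge to $\Gamma$. The sequence $t_k$ was arbitrary, so Theorem B follows. ∎

## 6. Proof of Theorem C

Let $q$ be a general homogeneous quartic in three variables. By Bertini's theorem, the projective closure of
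$$F_0=u_1u_2-x^3+q(u_1,u_2,x)=0$$
is smooth except for an $A_2$ point at the origin. For small $\lambda>0$ define $X_\lambda\subset\mathbb P^1\times\mathbb P^3$ by
$$F_0+3yx-2\lambda^3+E_\lambda=0 .$$
Here $E_\lambda$ is a general polynomial of bidegree $(2,4)$ with coefficients $O(\lambda^4)$. A general conic in the space of quartics meets the discriminant transversally at smooth points. So $X_\lambda$ is a smooth Calabi–Yau threefold with a Lefschetz fibration of the required kind.

Put $x=\lambda\xi$, $u_j=\lambda^{3/2}U_j$ and $y=\lambda^2Y$. The equation converges on compact sets to
$$U_1U_2=\xi^3-3Y\xi+2 .$$
For bounded $Y$, the critical point equations force $x=O(\lambda)$ and $u_j=O(\lambda^3)$. So in a fixed large $Y$-disc there are exactly three critical values $Y_j^\lambda$, and they tend to the cube roots of unity.

Let $\xi_1,\xi_2,\xi_3$ be the roots of the cubic. Up to a common constant factor, the periods of the $A_2$ roots converge to $(\xi_i-\xi_j)/i$. This is the integral of the residue form $dU_1\wedge d\xi/U_1$ over the sphere above a path joining two roots.

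**The limiting graph.** For $0\le Y<1$ there is one real root $\xi_3<0$ and a conjugate pair $\xi_1,\xi_2$, with $\operatorname{Im}\xi_1>0$ and $\operatorname{Re}\xi_1=-\xi_3/2$. The pair collides at $Y=1$. Its class $\alpha_1$ has $Z_{\alpha_1}dY>0$ on $[0,1)$.

For $\zeta=e^{2\pi i/3}$, the symmetry $(\xi,Y)\mapsto(\zeta\xi,\zeta^{-1}Y)$ preserves the cubic and the form $\xi\,dY$. It produces two more edges with classes $\alpha_2,\alpha_3$. It permutes the roots at $Y=0$ cyclically, so $\sum\alpha_j=0$.

**Persistence.** With the normalized periods of $X_\lambda$, put
$$W_j^\lambda(Y)=\int_Y^{Y_j^\lambda}Z_{\alpha_j}\,dY .$$
The sum $\sum_jW_j^\lambda$ is constant near $Y=0$. Let $\vartheta_\lambda\to0$ be its argument. In the limit, $Z_{\alpha_1}(0)$ and $Z_{\alpha_2}(0)$ are independent over $\mathbb R$. So there are points $Y_\lambda\to0$ with
$$\operatorname{Im}(e^{-i\vartheta_\lambda}W_j^\lambda(Y_\lambda))=0$$
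for $j=1,2$, and hence also for $j=3$.

Near $Y_j^\lambda$, the square $Z_{\alpha_j}^2$ is holomorphic with a simple zero. It converges there by the maximum principle. Thus $(e^{-i\vartheta_\lambda}W_j^\lambda)^{2/3}$ is a holomorphic coordinate on a fixed neighbourhood of the $j$th closed edge, and it converges as $\lambda\to0$. Real segments in these coordinates join $Y_\lambda$ to the three critical values. After multiplying $\Omega$ by a constant, they form an embedded tree on which $Z_{\alpha_j}dy>0$.

**Irreducibility.** By simultaneous resolution, the periods of the fibres over this tree converge to the period of the minimal resolution of $\{F_0=0\}$. The roots orthogonal to that period and to the polarization form $A_2$. So (F) applies.

Suppose $\alpha_1$ were reducible somewhere on its edge, for a sequence $\lambda\to0$. Its components would have classes in $A_2$. They would then include the two roots $\beta,\beta'$ with $\beta+\beta'=\alpha_1$. Comparing areas and passing to the limit gives
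$$|\xi_1-\xi_3|+|\xi_3-\xi_2|\le|\xi_1-\xi_2|$$
at some $Y\in[0,1]$. This is impossible, because $\xi_3<0<\operatorname{Re}\xi_1=\operatorname{Re}\xi_2$. The same argument applies to the other edges.

So the tree is a gradient graph for small $\lambda$. The fibres over $Y_\lambda$ form an $A_2$ degeneration with an equilateral triangle. By Theorem A(1) they have a three-holed sphere as a vertex. Fix a small $\lambda$ and apply Theorem B. ∎

## 7. Proof of Theorem D

**The threefold.** Let $S$ be the K3 surface
$$z^2=x_0^6+x_1^6+x_2^6\quad\text{in }\mathbb P(1,1,1,3),$$
with its Ricci-flat metric in the pulled-back hyperplane class. The involution $\iota:z\mapsto-z$ is an isometry with $\iota^*\sigma=-\sigma$. The real locus $\Sigma$ is a sphere on which $\iota$ acts antipodally. It is special Lagrangian for a suitable choice of the phase of $\sigma$.

Let $E=\mathbb C/\Lambda$ be an elliptic curve of unit area. Let $X$ be the crepant resolution of $(S\times E)/(\iota,-1)$. This is a simply connected projective Calabi–Yau threefold [Vo].

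As a Kähler class $\kappa$ on $X$ tends to the pullback $\kappa_0$ of the orbifold class, its Ricci-flat metric converges to the orbifold metric. The convergence is smooth on compact sets away from the exceptional divisors [To, CT]. This includes the image of $U\times E$, where $U$ is a small $\iota$-invariant neighbourhood of $\Sigma$.

For primitive $\lambda\in\Lambda$, let $N_\lambda$ be the image of $\Sigma\times\mathbb R\lambda$. It is a copy of
$$(S^2\times S^1)/\pm=\mathbb{RP}^3\#\mathbb{RP}^3.$$
It is special Lagrangian of phase $\arg\lambda$ for the orbifold metric.

*Claim. For all $\kappa$ close enough to $\kappa_0$, every $N_\lambda$ is homotopic to an embedded special Lagrangian of that phase.*

It suffices to prove this for large $k$ along arbitrary sequences $\kappa_k\to\kappa_0$ and $\lambda_k$. Rotate $w$ and $\Omega$ so that $\lambda_k$ is real and positive.

**Existence.** Apply Theorem 2.2 to $N_{\lambda_k}$ with $r_k=1$. The intrinsic pointed limits are $\Sigma\times\mathbb R$, its quotient by an involution, or a compact quotient. All are tame. The Kähler form is exact on $N_{\lambda_k}$, because $H^2(N_{\lambda_k};\mathbb R)=0$. We can take $b_k=0$. We obtain special Lagrangian immersions for which $B(\eta_k)$ is exact.

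**Embeddedness.** Remark 2.3 does not apply, because the sheets of $N_{\lambda_k}$ can be arbitrarily close together.

Lift to $U\times\mathbb C$. The lift is a union of embedded small graphs over the cylinders $\Sigma\times\{\operatorname{Im}w=c\}$, for $c\in\operatorname{Im}\Lambda$. It suffices to show that these graphs are pairwise disjoint. Since $B(\eta_k)$ is exact, the integral of $\operatorname{Im}(w\sigma)$ over a cross-section of the graph labelled $c$ is $c\operatorname{Area}\Sigma$.

Suppose that for infinitely many $k$ two graphs with labels $c_k\ne c_k'$ meet. Then $c_k'-c_k\to0$. So both are graphs $f_\eta,f_{\eta'}$ over one cylinder $\Sigma\times\mathbb R$, with $\|\eta\|,\|\eta'\|\to0$. The difference $\gamma_k=\eta'-\eta$ vanishes at some point, and $m_k=\|\gamma_k\|>0$.

The local estimate (2.2) gives
$$|d\gamma_k|_{0,\alpha}+|d{*\gamma_k}|_{0,\alpha}=o(m_k).$$
Together with Stokes' theorem it also gives, uniformly in $s$,
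$$\int_{\Sigma\times\{s\}}*\gamma_k=-\nu_k(c_k'-c_k)\operatorname{Area}\Sigma+o(m_k).$$
Here $\nu_k\to1$ is the normalizing factor of $\Omega$. Pass to a subsequence on which $(c_k-c_k')/m_k$ converges to some $\mu$.

Every limit of translates of $\gamma_k/m_k$ is a bounded, closed and coclosed form on $\Sigma\times\mathbb R$ with the same flux as $\mu\,ds$. By Lemma 2.1 it equals $\mu\,ds$. Centring at a zero of $\gamma_k$ gives $\mu=0$. But (2.1) supplies points where $|\gamma_k|\ge c\,m_k$, and centring there gives $\mu\ne0$. This contradiction proves the claim.

**Counting.** Fix one such $\kappa$. The resulting submanifolds $L_\lambda$ are rigid, because $b_1=0$ [Mc]. Their periods are $\int_{L_\lambda}\Omega=C\lambda$ for a constant $C>0$. So their homology classes are distinct, their volumes are $C|\lambda|$, and their phases are $\arg\lambda$. Primitive lattice vectors have positive density and dense directions. This proves Theorem D. ∎
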